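# A Brieskorn sphere that bounds a contractible Stein domain in $\mathbb C^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that $\Sigma(2,3,13)$ bounds a contractible Stein domain in $\mathbb C^2$. This disproves Gompf's conjecture on pseudoconvex embeddings of Brieskorn spheres. We also show that no Brieskorn homology sphere with reversed orientation has a symplectic rational homology ball filling.

## 1. Introduction

Brieskorn homology spheres $\Sigma(a_1,\dots,a_n)$, with $n\ge3$ and pairwise coprime $a_i\ge2$, are oriented as links of singularities. Gompf [Go] conjectured that none of them, with either orientation, bounds a Stein domain in $\mathbb C^2$. The previous results all support the conjecture.

- Mark and Tosun [MT1] proved that $-\Sigma(2,3,12k+1)$ has no acyclic weak symplectic filling. They also showed that the Akbulut–Kirby contractible manifold bounded by $\Sigma(2,3,13)$ is not Stein. They left open whether $\Sigma(2,3,13)$ has a pseudoconvex embedding.
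- They later proved that no positively oriented Brieskorn sphere is a contact type hypersurface in standard $\mathbb R^4$ [MT2].
- Following Etnyre, Ozbagci and Tosun [EOT], Alfieri, Cavallo and Matkovič [ACM] excluded symplectic rational homology ball fillings of $-\Sigma(a_1,\dots,a_n)$ for $n=3$. For $n>3$ they did so for contact structures without half convex Giroux torsion. They also excluded such fillings for the Milnor fillable structure on $\Sigma(a_1,\dots,a_n)$, except possibly for $\Sigma(3,4,5)$, $\Sigma(2,5,7)$ and $\Sigma(2,3,6k+1)$.
- The preprint [Maz] obstructs further Mazur manifolds. It records the stronger conjecture that no Brieskorn sphere has a symplectic rational homology ball filling.

Both conjectures are false.

**Theorem A.** *There is a contractible Stein domain $W\subset\mathbb C^2$ with $\partial W\cong\Sigma(2,3,13)$.*

By [MT2], the oriented manifold $\Sigma(2,3,13)$ therefore has a pseudoconvex embedding in $\mathbb C^2$ but no contact type embedding.

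For the other orientation, we extend the main theorem of [MT1] to all Brieskorn spheres by removing the torsion hypothesis of [ACM].

**Theorem B.** *For every $n\ge 3$, no contact structure on $-\Sigma(a_1,\dots,a_n)$ is weakly filled by a symplectic rational homology ball.*

Theorem B uses the preprint [ACM]. Theorem A does not.

To construct $W$, we put a Stein structure on $E\times[0,1]$, where $E$ is the figure-eight knot exterior, and attach one Stein 2-handle. The first step is inspired by Mitsumatsu's Anosov Liouville domains [Mi], Huang's mapping tori of contact contractions [Hu], and Smale's derived-from-Anosov maps. A different manifold obtained from $E\times[0,1]$ by adding a 2-handle, Gompf's cork, was recently shown to be Stein by Teng [Te].

## 2. Results used for Theorem A

We use Eliashberg's theorem that Weinstein domains admit Stein structures. In particular, attaching a 2-handle to a Stein domain along a Legendrian knot, with framing one less than the contact framing, gives a Stein domain [CE]. We also use the following three results.

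**(I) Liouville sums** (Avdek [Av, §1]). A Liouville surface $(R,\beta)$ in a contact 3-manifold, such as the ribbon of a Legendrian graph, has a standard neighbourhood $\mathcal N(R)$. This is $([-\epsilon,\epsilon]\times R,\ dz+\beta)$ with corners rounded. Given two disjoint Liouville embeddings of $R$, delete their standard neighbourhoods and glue the boundaries by $(z,q)\mapsto(-z,q)$. There is a Weinstein cobordism from the original contact manifold to the result. Smoothly, it is given by attaching $\mathcal N(R)\times[0,1]$ along the two neighbourhoods. Moreover, the boundary of the Weinstein domain $R\times D^2$ consists of two copies of $\mathcal N(R)$ glued by the same map.

**(II) Gluck twists** (Naylor–Schwartz [NS]). The Gluck twist of $S^4$ along any twist-roll spin of a knot of unknotting number one is diffeomorphic to $S^4$.

**(III) Stein embeddings** (Gompf [Go, Theorem 2.1]). Suppose a compact 4-manifold is smoothly embedded in a complex surface, and the induced almost-complex structure is homotopic to a Stein domain structure. Then the embedding is isotopic to one whose image is a Stein domain.

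## 3. A Stein structure on $E\times[0,1]$

Let $\mathbb T=\mathbb R^2/\mathbb Z^2$, with points $P=(x,y)$. The space $\mathbb T\times\mathbb R/2\pi\mathbb Z$ of oriented tangent directions has the contact form
$$\alpha=\cos\theta\,dy-\sin\theta\,dx .$$
Put $e(\theta)=(\cos\theta,\sin\theta)$ and $N(\theta)=(-\sin\theta,\cos\theta)$. Then $\xi=\ker\alpha$ is spanned by $e$ and $\partial_\theta$. Since $d\alpha=(\cos\theta\,dx+\sin\theta\,dy)\wedge d\theta$,
$$(e,\partial_\theta,N)\ \text{ is a positively oriented frame.}\tag{1}$$
An orientation-preserving diffeomorphism $f$ of $\mathbb T$ acts on directions by a coorientation-preserving contactomorphism $\hat f$.

Let
$$A=\begin{pmatrix}2&1\\1&1\end{pmatrix}=\begin{pmatrix}1&1\\0&1\end{pmatrix}\begin{pmatrix}1&0\\1&1\end{pmatrix}.$$
Its eigenvalues are $\lambda^{\pm1}$, with $1<\lambda<3$. Its expanding direction is an angle $\theta_u\in(0,\pi/2)$.

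Choose a smooth odd function $\nu:\mathbb R/\mathbb Z\to\mathbb R$ that is positive on $(0,\frac12)$, equals $x$ for $|x|\le\frac14$, and equals $\frac12-x$ near $\frac12$. Let $\chi_T$ be the flow of $\nu\,\partial_x$. For $T\ge T_0=\log3$, set
$$f_T=(\chi_T\times\chi_T)\circ A,\qquad \varphi_T=\hat f_T .$$
Write $f=f_{T_0}$, $G_t=(3A)^t$ and $\rho=1/80$. Then $f=G_1$ on the disc $|P|\le2\rho$.

Fix a small $r>0$, and let $D$ be the open disc of radius $r$ about $0$. Define
$$\eta=\arcsin 2r,\qquad\theta^-=-\eta,\qquad \theta^+=\tfrac\pi2+\eta,$$
$$J=[\theta^-,\theta^+],\qquad H=(\mathbb T\setminus D)\times J .$$
Thus $H$ is a genus two handlebody.

We have $f_T(D)\supset\overline D$, because $\lambda<3$. The matrix $A$ sends the directions in $J$ into $(0,\pi/2)$, and $\chi_T\times\chi_T$ preserves that interval of directions. Hence $\varphi_T(H)\subset\operatorname{int}H$. This gives a closed contact manifold
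$$Y_T=(H\setminus\operatorname{int}\varphi_TH)/(z\sim\varphi_Tz)=\Big(\bigcup_{k\in\mathbb Z}\varphi_T^kH\setminus\bigcap_{k\in\mathbb Z}\varphi_T^kH\Big)\Big/\langle\varphi_T\rangle .\tag{2}$$
These manifolds vary smoothly with $T$. By Gray stability they are all contactomorphic to $Y:=Y_{T_0}$.

Let
$$E=\{(P,t)\in\mathbb T\times[0,1]:P\notin G_t(D)\}\big/\big((P,0)\sim(f(P),1)\big).$$
This is the punctured torus bundle with monodromy $A$, which is the figure-eight knot exterior. We identify $\partial D\times\mathbb R/\mathbb Z$ with $\partial E$ by $(P,t)\mapsto(G_tP,t)$. Lifting loops to the cover in (2) and forgetting $\theta$ defines a homomorphism
$$\pi_1(Y)\to\pi_1(\mathbb T\setminus0)\rtimes\mathbb Z=\pi_1(E).\tag{3}$$

Consider the graph
$$\Lambda=\{y=\tfrac12,\ \theta=0\}\ \cup\ \{x=y=\tfrac12,\ 0\le\theta\le\tfrac\pi2\}\ \cup\ \{x=\tfrac12,\ \theta=\tfrac\pi2\}.$$
It consists of two Legendrian circles joined by a Legendrian arc, and it is a spine of $H$.

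**Lemma 1.** *Every neighbourhood of $\Lambda$ contains $\varphi_T(H)$ for all large $T$.*

*Proof.* The set $\hat A(H)$ is compact in $(\mathbb T\setminus0)\times(0,\pi/2)$. Take a sequence $(x_k,y_k,\theta_k)\to(x,y,\theta)$ in this set, and times $T_k\to\infty$. Suppose the images $(x_k',y_k',\theta_k')$ under the lifts of $\chi_{T_k}\times\chi_{T_k}$ converge to $(x',y',\theta')$. It suffices to show that this limit lies in $\Lambda$.

By symmetry, assume $y\ne0$. Then $y'=\frac12$ and $\chi_{T_k}'(y_k)\to0$. If $x'=\frac12$ we are done, since $\theta'\in[0,\pi/2]$.

Otherwise $x=0$. The derivative $\chi'_{T_k}(x_k)$ equals $\nu(x_k')/\nu(x_k)$, or $e^{T_k}$ if $x_k=0$. It is bounded below by a positive constant, because $|x_k'|\ge|x_k|$ and $x_k'$ stays away from $\frac12$. Therefore
$$\tan\theta_k'=\tan\theta_k\cdot\frac{\chi'_{T_k}(y_k)}{\chi'_{T_k}(x_k)}\longrightarrow0,$$
and the limit lies on the first circle of $\Lambda$. ∎

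**Proposition 2.** *The contact manifold $Y$ bounds a Stein domain $V\cong E\times[0,1]$. The inclusion $Y\to V$ induces (3).*

*Proof.* Let $R$ be a thin ribbon of $\Lambda$, and let $\mathcal N=\mathcal N(R)\subset\operatorname{int}H$. By Lemma 1, choose $T$ so that $\varphi=\varphi_T$ maps $H$ into $\operatorname{int}\mathcal N$. Replacing $H$ by $\mathcal N$ does not change the right side of (2). So
$$Y\cong(\mathcal N\setminus\operatorname{int}\varphi\mathcal N)/(z\sim\varphi z).\tag{4}$$

Write $\partial(R\times D^2)=\mathcal N\cup\mathcal N'$ as in (I). The sets $\mathcal N'$ and $\varphi(\mathcal N)$ are disjoint standard neighbourhoods of two Liouville embeddings of $R$. Their Liouville sum is exactly (4). By (I), $Y$ bounds a Stein domain $V$.

Smoothly, $R\times D^2$ is $\mathcal N\times[0,1]$, with ends $\mathcal N$ and $\mathcal N'$. Thus $V$ is the mapping torus of the embedding $\varphi:\mathcal N\to\operatorname{int}\mathcal N$, with corners rounded. Its diffeomorphism type depends only on the isotopy class of this embedding.

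The region $H\setminus\operatorname{int}\mathcal N$ is a collar, so we may use $\varphi:H\to\operatorname{int}H$ instead. This embedding covers $f_T$ and is increasing on each interval $\{P\}\times J$. It is therefore isotopic to the monodromy of $E$ times $\mathrm{id}_J$, followed by shrinking along a collar. Hence $V\cong E\times J$. The description as a mapping torus also shows that the map on fundamental groups is (3). ∎

## 4. The Legendrian knot

From now on $T=T_0$.

### A decomposition of $Y$

Let $I=(\theta_u-\frac\pi2,\theta_u+\frac\pi2)$, which contains $J$. The contact flow $\hat G_t$ acts on $(\mathbb R^2\setminus0)\times I$. Call its generator $X$. The flow strictly increases $|P|$ and moves $\theta$ towards $\theta_u$. So each orbit meets the boundary of $(\mathbb R^2\setminus D)\times J$ exactly once, and $X$ points inwards along every face.

Interpolate from $H_0=H$ to $H_1=\hat f(H)$ by handlebodies
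$$H_t=\{(P,\theta):P\notin G_t(D),\ \theta_t^-(P)\le\theta\le\theta_t^+(P)\}.$$
Using a cutoff function, arrange that $\partial_t\theta^+_t<0<\partial_t\theta_t^-$, and that $H_t=\hat G_t(H)$ over $|P|\le\rho$.

The surfaces $\partial H_t$ fibre $Y$. Their top faces sweep out a copy $E_+$ of $E$. Their bottom faces sweep out a copy $E_-$ with the opposite orientation. Their side faces are parametrized by $(z,t)\mapsto\hat G_tz$. Thus
$$Y=E_+\ \cup\ (\partial D\times J\times\mathbb R/\mathbb Z)\ \cup\ E_- .\tag{5}$$

Define the *neck* of $Y$ to be the set of points $\hat G_t(P,\theta)$ with $(P,\theta)\in\partial H$, $|P|<\rho/10$ and $0\le t\le1$. It is an open contact submanifold of $((\mathbb R^2\setminus0)\times I)/\hat G_1$, and $X$ is defined on it. Extend $X$ along the top and bottom faces of $H$ as a smooth field pointing into $H$.

### The knot

The following four arcs on $\partial H$ form a simple closed curve, in the order listed.

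- $a_+$ is the segment at height $\theta^+$ from $-rN(\theta^+)$ to $(0,1)+rN(\theta^+)$.
- $c_+$ is the arc $(rN(\theta),\theta)$, with $\theta$ decreasing through $J$.
- $a_-$ is the segment at height $\theta^-$ from $rN(\theta^-)$ to $(1,0)-rN(\theta^-)$.
- $c_-$ is the arc $(-rN(\theta),\theta)$, with $\theta$ increasing through $J$.

Since $\sin\eta=2r$, the segment $a_\pm$ has direction $e(\theta^\pm)$. Since $N'=-e$, the arcs $c_\pm$ are also Legendrian.

Choose a smooth nondecreasing function $\sigma$, independent of $r$, equal to $0$ for $\theta\le\theta_u/3$ and to $1$ for $\theta\ge2\theta_u/3$. Replace $c_-$ by
$$c(\theta)=\hat G_{\sigma(\theta)}\big(-rN(\theta),\theta\big).$$
In $Y$, this arc has the same endpoints as $c_-$, but it winds once in the $t$ direction. Let
$$\kappa=a_+\cup c_+\cup a_-\cup c\subset Y,$$
framed by the vector field $X$.

**Proposition 3.** *For small $r$, the framed knot $\kappa$ is isotopic to a Legendrian knot with framing one less than its contact framing.*

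*Proof.* Near the puncture, write $P=u\,e(\theta)+h\,N(\theta)$. Then
$$\alpha=dh+u\,d\theta .$$
The pair $(\theta,h)$ specifies an oriented line in the plane, so the flow descends to these two coordinates. It multiplies $h$ by $3^t/|A^te(\theta)|$. Since $\lambda<3$, it increases $|h|$ with positive derivative when $h\ne0$.

The function $\sigma$ varies only where $\theta<\theta_u$, and there the flow increases $\theta$. So the $\theta$-coordinate has positive derivative along $c$. Thus $c$ projects to the graph of a negative function $h(\theta)$. This graph is obtained by moving a segment of $\{h=-r\}$ along the flow. It is therefore transverse to the flow and meets each orbit at most once.

Keep $(\theta,h)$ fixed along $c$, and change $u$ linearly to $-h'(\theta)$. The final arc is Legendrian. Nothing moves near the ends, where $c$ is already Legendrian. The moving part is a fixed compact family of arcs scaled by $r$ in the $P$ coordinate, so it stays in the neck for small $r$.

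Throughout this deformation, the projection shows that the arc remains embedded in the quotient and transverse to $X$. It also misses the rest of $\kappa$. Indeed, $c_+$ has $h>0$, and the parts of $a_\pm$ in the neck project to the endpoints of the projections of $c_+$ and $c$.

We now have a piecewise smooth Legendrian knot framed by $X$. Along $c_+$ we have $\alpha(X)=X(h)>0$. Along the new arc, $\alpha(X)=X(h)-h'(\theta)X(\theta)$ never vanishes, by transversality, and it is negative at the ends. In particular, $X$ is transverse to $\xi$ at the four corners. We round them to obtain a smooth Legendrian knot.

It remains to count the signed passages of $X$ through $\xi$, each of which contributes half a twist. They occur only along $a_\pm$. There the tangent vector is $e$, and by (1) the normal plane has oriented basis $(\partial_\theta,N)$.

- Along $a_+$, the $\partial_\theta$-component of $X$ is negative. Its $N$-component goes from negative to positive. This is one net clockwise passage.
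- Along $a_-$, the $\partial_\theta$-component is positive. The $N$-component goes from positive to negative. This is again one net clockwise passage.

Hence $X$ has twisting $-1$ relative to the contact framing. ∎

Let $W$ be obtained from $V$ by attaching a 2-handle along the framed knot $\kappa$. By Propositions 2 and 3, **$W$ is a Stein domain**. It is acyclic, because $V$ is a homology circle and $\kappa$ generates $H_1(V)$.

## 5. The boundary is $\Sigma(2,3,13)$

Let $\overline E_\pm=E_\pm\cup(\overline D\times\mathbb R/\mathbb Z)$ be the closed torus bundles, and let $g=\{0\}\times\mathbb R/\mathbb Z$.

The endpoints of $a_\pm$ are joined by a diameter $d_\pm$ of $\overline D$. Let $F_\pm\subset\overline E_\pm$ be the union of the annulus $d_\pm\times\mathbb R/\mathbb Z$ with the band obtained by thickening $a_\pm$ in the $t$ direction. This surface is a torus with one boundary component. Its curves $n_\pm=a_\pm\cup d_\pm$ and $g$ meet once.

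Write $\tau_n$ for the right-handed Dehn twist along a curve $n$, and $\Delta$ for the right-handed boundary twist.

**Lemma 4.** *There is a sign $\varepsilon$, the same in both cases, such that $F_\pm$ is a page of an open book on $\overline E_\pm$ with monodromy $(\Delta\tau_{n_\pm})^\varepsilon$.*

*Proof.* Choose a smooth nondecreasing function $b$ with $b(s+1)=b(s)+1$ and $b=0$ on $[-0.4,0.4]$. The two factors of $A$ are isotopic, by linear interpolation, to
$$(x,y)\mapsto(x+b(y),y),\qquad (x,y)\mapsto(x,y+b(x)).$$
These are Dehn twists of opposite handedness along $\{y=\frac12\}$ and $\{x=\frac12\}$.

So $f$ is isotopic to their product through diffeomorphisms that fix $0$ and whose derivatives at $0$ have nonnegative entries. The matrices $G_t$, for $0\le t\le 1$, also have nonnegative entries. A loop of such matrices is null-homotopic in $GL_2^+(\mathbb R)$, because it keeps $(1,1)$ in the positive quadrant. Therefore our framing of $g$ corresponds to the product framing.

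It follows that $\overline E_+$ is obtained from $\mathbb T\times\mathbb R/\mathbb Z$ by $\varepsilon$-surgery on $\gamma_x$ and $(-\varepsilon)$-surgery on $\gamma_y$, for some $\varepsilon=\pm1$. Here
$$\gamma_x=\{y=\tfrac12,\ t=t_1\},\qquad \gamma_y=\{x=\tfrac12,\ t=t_2\},$$
and $0,t_1,t_2$ are distinct. After straightening $n_+$, the surface $F_+$ is a neighbourhood of $\{y=0\}\cup\{t=0\}$ in the torus $\{x=0\}$.

The curve $\gamma_x$ is a fibre of the trivial circle bundle over the $(y,t)$-torus. Surgery on it gives the circle bundle of Euler number $-\varepsilon$. This has an open book with monodromy $\Delta^\varepsilon$, whose pages are the punctured tori $\{x=\text{const}\}$. The surface $F_+$ is isotopic to a page. The curve $\gamma_y$ lies in another page, where it is parallel to $n_+$. Surgery on it composes the monodromy with $\tau_{n_+}^\varepsilon$.

For $F_-$, the roles of $\gamma_x$ and $\gamma_y$ are exchanged, which changes the sign. The orientation of $\overline E_-$ is opposite to that of $\overline E_+$, which changes it back. ∎

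**Proposition 5.** *As oriented manifolds, $\partial W\cong\Sigma(2,3,13)$.*

*Proof.* On the middle piece of (5), use the coordinates $\psi=\arg P-\theta$, $\theta$ and $t$. Then
$$c_+=\{\psi=\tfrac\pi2,\ t=0\},\qquad c=\{\psi=-\tfrac\pi2,\ t=\sigma(\theta)\},\qquad X=\partial_t .$$
Absorb this piece into $E_-$ as a collar. Now $Y=E_+\cup E_-$, glued by a rotation of $\partial D$ times the identity in $t$. The knot is $\kappa=k_+\cup k_-$. Here $k_+=a_+$, and $k_-$ is $a_-$ with one end dragged once around its $t$-circle.

Drag the corresponding foot of the band of $F_-$ in the same way. This is an isotopy of $F_-$. Afterwards its band has core $k_-$, and $n_-$ differs from $k_-\cup d_-$ by one Dehn twist along $g$. The bands of $F_+$ and $F_-$ together define the framing $X$.

A regular neighbourhood $\nu F_\pm$ is the union of $\overline D\times\mathbb R/\mathbb Z$ and a tube around $k_\pm$. Let $C_\pm=\overline E_\pm\setminus\operatorname{int}\nu F_\pm$. Its boundary is the union of a twice-punctured torus and an annulus.

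The exterior of $\kappa$ is $C_+\cup C_-$, glued along the twice-punctured tori. The surgery slope crosses each of the two annuli once. So the surgery amounts to gluing these annuli together, matching the $X$-pushoffs of $k_+$ and $k_-$.

The resulting map $\partial C_+\to\partial C_-$ extends to a diffeomorphism $\nu F_+\to\nu F_-$ taking $F_+$ to $F_-$. On the solid tori the extension is the rotation, and on the tubes it matches the bands.

Thus $\partial W$ is obtained by cutting the two open books along a page and gluing them to each other. This gives an open book whose monodromy is the product of the two monodromies. Here we orient $F_-$ so that $F_+\to F_-$ preserves orientation. Lemma 4 holds for either orientation of the page.

The identification sends $n_+$ to $k_-\cup d_-$, which meets $n_-$ once. So, up to conjugacy, the monodromy is $(\Delta^2\tau_a\tau_b)^\varepsilon$ for two curves $a,b$ meeting once. By the chain relation $\Delta=(\tau_a\tau_b)^6$, this equals
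$$(\tau_a\tau_b)^{13\varepsilon}.$$
Since $\tau_a\tau_b$ is the monodromy of the trefoil, $\partial W$ is the 13-fold cyclic branched cover of a trefoil. That is, $\partial W\cong\pm\Sigma(2,3,13)$. As $W$ is Stein and acyclic, the main theorem of [MT1] excludes the minus sign. ∎

## 6. $W$ is contractible

Take the base point $P_0=r\,e(\theta_u)$. In this section, $x$ and $y$ denote the horizontal and vertical loops through $P_0$ in $\mathbb T\setminus0$, and $t$ denotes the loop $\{P_0\}\times\mathbb R/\mathbb Z\subset\partial E$.

The word of a loop in $\mathbb T\setminus0$ is read from its crossings with the integer grid. An eastward crossing gives $x$, and a northward crossing gives $y$. The segments from $P_0$ to $P_0+(2,1)$ and to $P_0+(1,1)$ read $xyx$ and $xy$, since $\frac12<\tan\theta_u<1$. Therefore
$$\pi_1(E)=\langle x,y,t\mid txt^{-1}=xyx,\ \ tyt^{-1}=xy\rangle .$$
The arcs $a_+,c_+,a_-,c$ contribute $x^{-1}$, $yx$, $y^{-1}$ and $xyt$, respectively. By Proposition 2, $\pi_1(W)$ has the additional relation
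$$x^{-1}yxy^{-1}xy\,t=1 .$$

Put $s=xy^{-1}$. Using $xyt=ty$, this relation becomes $t=s^{-1}y^{-1}s$. Hence
$$y=st^{-1}s^{-1},\qquad x=s^2t^{-1}s^{-1},$$
and the relation $tyt^{-1}=xy$ reads
$$tst^{-1}s^{-1}t^{-1}=s^2t^{-2}s^{-1}.\tag{6}$$

The two relations of $\pi_1(E)$ give $t(y^{-1}x)t^{-1}=x$. Since $y^{-1}x=sty$, this says $ts\,xy=x$. Substituting for $x$ and $y$ gives $ts^3t^{-1}=s^2$. With $p=st$, we obtain
$$p^{-1}s^2p=s^3.\tag{7}$$
Substitute $t=s^{-1}p$ in (6) and apply (7) twice:
$$sp^{-2}s=p^{-1}s^3p^{-1}sp^{-1}=p^{-3}s^2 .$$
Thus
$$sp^2s^{-1}=p^3.\tag{8}$$

Relations (7) and (8) form a classical presentation of the trivial group. Indeed, (7) gives $p^{-2}s^4p^2=s^9$ and $p^{-3}s^8p^3=s^{27}$. By (8), also $p^{-3}s^8p^3=sp^{-2}s^8p^2s^{-1}=s^{18}$. So $s^9=1$, and its conjugate $s^4$ is trivial too. Hence $s=1$, and then $p=1$ by (8).

So $W$ is simply connected and acyclic, and therefore contractible.

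## 7. The embedding in $\mathbb C^2$

**Proposition 6.** *Attach a 2-handle to $E\times[0,1]$, with any framing, along a knot $\kappa$ that generates $H_1(E\times[0,1])$. The result embeds smoothly in $S^4$.*

*Proof.* Let $m,l\subset\partial E$ be the meridian and longitude of the figure-eight knot. Let $s$ denote the circle factor of $E\times S^1$. Form
$$Z=(E\times S^1)\cup(T^2\times D^2),$$
where the boundary of the disc is glued to the class $l+s$.

The manifold $Z$ is the result of surgery on a roll-spun figure-eight knot. To see this, recall that the roll is the diffeomorphism of $E$ that twists a boundary collar once in the $l$ direction [Li]. Surgery on the roll-spun knot gives the mapping torus of the roll, filled by $\partial E\times D^2$. Undoing the roll by an isotopy that rotates $\partial E$ identifies this mapping torus with $E\times S^1$. It changes the filling curve to $s\pm l$, with sign given by the direction of the roll.

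Consequently, the two framed surgeries on the circle $m\subset Z$ give $S^4$ and the Gluck twist on the roll-spun knot. The figure-eight knot has unknotting number one. By (II), *both surgeries on $m$ give $S^4$*.

We claim that every embedded circle generating $H_1(Z)\cong\mathbb Z$ is carried to $m$ by a diffeomorphism of $Z$.

The group $\pi_1(Z)$ is obtained from $\pi_1(E)$ by making $l$ central, and $s=l^{-1}$. After orienting the circle, write its class as $wm$, with $w$ in the fibre subgroup. Modulo $l$, the fibre subgroup is $\mathbb Z^2$. Conjugating $wm$ by an element $v$ of that subgroup changes $w$ by $(1-A^{\pm1})v$ modulo $l$. The matrix $1-A^{\pm1}$ is invertible over $\mathbb Z$. So $wm$ is conjugate to $ms^j$ for some $j$.

Rotation of the $S^1$ factor extends to a circle action on $Z$. The fibration $E\to S^1$ extends to an invariant map $\pi:Z\to S^1$, since it is constant in the $l$ and $s$ directions. Orient its target so that it has degree one on $m$. The diffeomorphism $z\mapsto\pi(z)^{-j}\cdot z$ then takes $ms^j$ to $m$. Homotopic circles in a 4-manifold are isotopic, so the claim follows.

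Finally, embed $E\times[0,1]$ in $E\times S^1\subset Z$, and push $\kappa$ slightly outside it. Frame the pushed circle by the 2-handle framing together with the outward normal. Surgery on this circle replaces $S^1\times D^3$ by $D^2\times S^2$. The product of $D^2$ with a hemisphere is then the required 2-handle on $E\times[0,1]$. By the claim, the surgered manifold is $S^4$. ∎

**Proof of Theorem A.** By Sections 4–6, $W$ is a contractible Stein domain with boundary $\Sigma(2,3,13)$. By Proposition 6, it embeds smoothly in $S^4$, and hence in $\mathbb C^2$. After a reflection if necessary, the embedding preserves orientation. Since $W$ is contractible, all almost-complex structures inducing its orientation are homotopic. By (III), the embedding is isotopic to one whose image is a Stein domain. ∎

## 8. The opposite orientation

Write $M(e_0;r_1,\dots,r_n)$ for surgery on an $e_0$-framed unknot together with $n$ meridians with coefficients $-1/r_i$. Call a contact structure *zero-twisting* if some Legendrian regular fibre has contact framing equal to its fibration framing. We use the following facts.

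**(a)** A weak filling of a rational homology sphere can be deformed to a strong filling [OO].

**(b)** If $\Sigma(a_1,\dots,a_n)$ bounds a rational homology ball, its negative definite star-shaped plumbing has central weight $-1$ [IM].

**(c)** A contact structure on $-\Sigma(a_1,\dots,a_n)$ with a symplectic rational homology ball filling is zero-twisting [ACM, proof of Theorems 1.4 and 1.5].

**(d)** In a tight zero-twisting structure, the singular fibres have disjoint neighbourhoods with convex boundaries, each with two dividing curves parallel to the regular fibre [CGH].

**(e)** No tight structure on $M(-2;r_1,r_2,r_3)$, with $0<r_i<1$, is zero-twisting [Wu, Theorem 1.4].

**(f)** Suppose a standard neighbourhood of a transverse knot in a strongly fillable manifold contains, in its interior, a concentric torus whose characteristic foliation consists of longitudes. Delete the solid torus it bounds and collapse these longitudes. The resulting contact manifold is weakly fillable ([Ga]; see [BE] for this description of the surgery).

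The new step is the following proposition, which has no hypothesis on torsion.

**Proposition 7.** *Let $n\ge3$, $0<r_i<1$ and $1-n+\sum r_i>0$. Then no zero-twisting contact structure on $M(1-n;r_1,\dots,r_n)$ is weakly fillable.*

*Proof.* Suppose one is. It is tight, and it is strongly fillable by (a). Choose neighbourhoods $V_i$ as in (d).

Label a slope on $\partial V_i$ by the Seifert invariant that filling along it produces. The meridian has slope $r_i$, and the dividing curves have slope $\infty$. By Honda's classification [Ho], $V_i$ contains concentric solid tori with convex boundary and two dividing curves of any rational slope in $(r_i,\infty)$.

Fix $i\ge4$, and let $r'$ be the largest Farey neighbour of $r_i$. Then $r_i<r'\le1$, and $r'$ has smaller denominator than $r_i$. Take a concentric solid torus whose dividing slope $r''>r'$ is a Farey neighbour of $r'$.

The shortest Farey path from its meridian to its dividing slope is $r_i,r',r''$. By [Ho], it therefore has exactly two tight structures. They are the rotationally symmetric model with its two coorientations. In either case, it contains a standard neighbourhood of a transverse core, with the linearly foliated torus of slope $r'$ in its interior.

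The slope $r'$ is longitudinal, so (f) applies. It replaces $r_i$ by $r'$, changes the contact structure only inside $V_i$, and produces a weakly fillable manifold. The number $1-n+\sum r_j$ has increased, so it is still positive. Thus the new manifold is a rational homology sphere, and it is strongly fillable by (a).

Repeat this until $r_i=1$ for every $i\ge4$. We obtain a tight structure on
$$M(1-n;r_1,r_2,r_3,1,\dots,1)=M(-2;r_1,r_2,r_3).$$
The torus $\partial V_1$ still has vertical dividing curves, so this structure is zero-twisting. This contradicts (e). ∎

**Proof of Theorem B.** Suppose such a filling exists. By (b), $\Sigma(a_1,\dots,a_n)=M(-1;\rho_1,\dots,\rho_n)$, with $0<\rho_i<1$ and $\sum\rho_i<1$. Its orientation reversal is $M(1-n;1-\rho_1,\dots,1-\rho_n)$, which satisfies the hypotheses of Proposition 7. By (a) and (c), the filled contact structure is zero-twisting. This contradicts Proposition 7. ∎
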